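\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{The delay of KPP fronts in quasi-periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study KPP equations with nonlocal or random dispersal in smooth quasi-periodic media with $d$ Diophantine frequencies. If $d\leq3$, every solution with compactly supported initial datum converges to one translate of a quasi-periodic front of minimal speed, delayed by $\frac{3}{2p^*}\ln t$. No smallness of the heterogeneity is needed. For general $d$, the same holds whenever the infimum defining the spreading speed is attained. The number three is optimal: for every $d\geq4$ we give an explicit smooth Diophantine medium for the classical equation in which the delay is exactly of order $t^{(d-3)/(d-1)}$.
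\end{abstract}

\keywords{Nonlocal dispersal, quasi-periodic media, critical front, logarithmic delay, localization}
\maketitle

\section{Introduction}

This paper is concerned with the precise position, for large time, of the front in the problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
&u_t=\cD u+f(x,u),\qquad t>0,\ x\in\R,\\
&u(0,\cdot)=u_0\in C_c(\R),\quad 0\leq u_0\leq1,\quad u_0\not\equiv0.
\end{aligned}\right.
\end{equation}
Here $f$ is of KPP type, for instance $f=r(x)u(1-u)$, and the dispersal is either nonlocal or random:
\[
\text{(N)}\ \ \cD u=\int_\R K(x,y)\big(u(y)-u(x)\big)dy,\qquad\text{(R)}\ \ \cD u=(a(x)u_x)_x .
\]
The homogeneous case of (R) goes back to Fisher \cite{F} and to Kolmogorov, Petrovsky and Piskunov \cite{KPP}. Bramson \cite{Br} proved that the solution converges to the wave of minimal speed $c^*$, placed at
\begin{equation}\label{bramson}
c^*t-\frac{3}{2p^*}\ln t+x_\infty,
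\end{equation}
where $p^*$ is the decay rate of that wave. PDE proofs were found by Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR1,NRR}. For homogeneous nonlocal dispersal, see Graham \cite{G} and Roquejoffre \cite{Ro}.

In periodic media the speed was determined by G\"artner and Freidlin \cite{GF}. The logarithmic delay for (R) was proved in \cite{HNRR2}, with a bounded shift in place of $x_\infty$. Related results hold for periodic branching Brownian motion \cite{LTZ} and on periodic lattices \cite{HW}.

Much less is known in almost periodic media. The existence of a spreading speed was proved by Berestycki and Nadin \cite{BN} for (R) and by Liang and Zhou \cite{LZ,LZ2} for (N). These results locate the front up to $o(t)$. Nadin and Rossi \cite{NR} constructed transition fronts for (R) when the infimum in the formula for $c^*$ is attained, and verified this condition for small smooth Diophantine coefficients. They asked whether the front of minimal speed has an almost periodic profile and whether it attracts solutions of the Cauchy problem. Lattice equations are treated in \cite{LWZZ}. Recently Liang, Xu, Zhou and Zhou \cite{LXZZ} showed that a positive Lyapunov exponent at the spectral edge excludes fast fronts, and produces unbounded widths for slowly decaying data. To our knowledge, the term following $c^*t$ for compactly supported data had not been determined in quasi-periodic media, for either type of dispersal.

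In this paper we find this term in smooth Diophantine media. We first prove that, if the infimum is attained, the critical front is quasi-periodic and the solution converges to it at the position \eqref{bramson}. This answers the two questions of \cite{NR} for such media, and covers nonlocal dispersal as well. Then we prove that the infimum is always attained when there are at most three frequencies, however large the coefficients are. Finally, we show that Bramson's law can fail for any number $d\geq4$ of frequencies: in an explicit example the delay is of order $t^{(d-3)/(d-1)}$. Algebraic delays were known in media varying slowly in time \cite{FZ}. In our example the medium is independent of time, and the cause is localization.

\section{Preliminaries: assumptions, definitions, results}

Let $\T^d=\R^d/\Z^d$, and let $|\theta|$ be the distance from $\theta\in\T^d$ to $0$. The medium is given by a frequency vector $\omega\in\R^d$ and an arbitrary phase $\theta\in\T^d$. The following assumptions are in force throughout.

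\smallskip\noindent
(H1) There are $c,\tau>0$ such that $|k\cdot\omega|\geq c|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$.

\noindent
(H2) $f(x,u)=F(\theta+\omega x,u)$ with $F\in C^\infty(\T^d\times[0,1])$ and $F(\cdot,0)=F(\cdot,1)=0$. For $0<u<1$, $F(\cdot,u)>0$ and $F_u(\cdot,u)\leq F_u(\cdot,0)$.

\noindent
(H3) In case (R), $a(x)=A(\theta+\omega x)$ with $0<A\in C^\infty(\T^d)$. In case (N), $K(x,y)=K(y,x)=J(\theta+\omega x,y-x)\geq0$. The function $J$ and all its derivatives in the first variable are continuous, $J(\cdot,0)>0$, and $J(\cdot,\xi)=0$ for $|\xi|\geq1$.

\smallskip
Put $r(x)=f_u(x,0)$ and $\cL=\cD+r$, and in case (N) put $b(x)=\int K(x,y)dy$. The operator $\cL$ is self-adjoint on $L^2(\R)$, whose norm we write $\|\cdot\|$. The letters $c,C$ denote positive constants which may change from line to line.

\begin{defn}
The generalized principal eigenvalue $\lambda_1$ is the supremum of the spectrum of $\cL$. We write $q_\gamma$ for the quadratic form of $\gamma-\cL$, and $q=q_{\lambda_1}\geq0$.
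\end{defn}

The number $\lambda_1$ is continuous in $\theta$ and invariant under $\theta\mapsto\theta+\omega x$, so it is independent of $\theta$. Wide test functions give $\lambda_1\geq\inf r>0$.

\begin{prop}\label{prop}
For each $\gamma>\lambda_1$, the equation $\cL\phi=\gamma\phi$ has a positive solution which is square integrable near $+\infty$, unique up to a factor. It has the form
\[
\phi_\gamma(x)=e^{-\mu(\gamma)x}\Phi_\gamma(\theta+\omega x),\qquad\int_{\T^d}\ln\Phi_\gamma=0,
\]
where $\mu(\gamma)$ and $\Phi_\gamma(\theta)$ are positive smooth functions of $\gamma$ and $(\gamma,\theta)$. Moreover $\mu'>0$, $\mu''<0$, and $\mu(\gamma)=O(\sqrt\gamma)$ as $\gamma\to\infty$.
\end{prop}

Now define
\[
c^*=\inf_{\gamma>\lambda_1}\frac{\gamma}{\mu(\gamma)},\qquad\mu_0=\lim_{\gamma\downarrow\lambda_1}\mu(\gamma),\qquad\mu_1=\lim_{\gamma\downarrow\lambda_1}\mu'(\gamma)\in(0,+\infty].
\]
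This is the formula for the speed in \cite{BN,LZ}, parametrized by the eigenvalue as in \cite{NR}. Since $\mu-\gamma\mu'$ is strictly increasing, the infimum is attained if and only if
\begin{equation}\label{cond}
\lambda_1\mu_1>\mu_0 .
\end{equation}
The minimizer $\gamma^*$ is then unique. We set $p^*=\mu(\gamma^*)$, so that $c^*=\gamma^*/p^*=1/\mu'(\gamma^*)$.

Our main results are the following three theorems.

\begin{thm}\label{thmA}
Assume \eqref{cond}. Then:\\
1) There is a unique continuous $U:\R\times\T^d\to[0,1]$ such that $U(x-c^*t,\theta+\omega x)$ solves $u_t=\cD u+f(x,u)$ in $\R^2$ for every phase, and $U(z,\cdot)\sim ze^{-p^*z}\Phi_{\gamma^*}$ uniformly as $z\to+\infty$. It is nonincreasing in $z$ and tends to $1$ uniformly as $z\to-\infty$.\\
2) For every solution $u$ of \eqref{eq} there is $x_\infty\in\R$ such that
\[
\lim_{t\to\infty}\ \sup_{x\geq0}\Big|u(t,x)-U\Big(x-c^*t+\frac{3}{2p^*}\ln t-x_\infty,\ \theta+\omega x\Big)\Big|=0 .
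\]
\end{thm}

\begin{thm}\label{thmB}
If $d\leq3$, then $\mu_1=+\infty$. Hence the conclusions of Theorem \ref{thmA} hold under (H1)--(H3) alone.
\end{thm}

For $d\geq4$, set $m=d-1$, $\alpha=(2^{1/d},\dots,2^{m/d})$ and $V(\vt)=\frac1m\sum_j\cos^2\pi\vt_j$ for $\vt\in\T^m$. Fix an even $W\in C_c^\infty(-1,1)$ with $0\leq W\leq1$ and $W(0)>0$. Let $E_W>0$ be the largest eigenvalue of $\partial_{xx}+W$, and fix $r_0\in(0,E_W)$. For $L>2$ define
\begin{equation}\label{example}
r^\vt(x)=r_0+\sum_{n\in\Z}V(\vt+n\alpha)\,W(x-nL).
\end{equation}
This is the value at $(0,\vt)+\omega x$, with $\omega=(1,\alpha)/L$, of the smooth function
\[
(\theta_0,\theta')\mapsto r_0+\sum_nV\big(\theta'+(n-\theta_0)\alpha\big)W\big(L(\theta_0-n)\big)
\]
on $\T^d$. The vector $\omega$ satisfies (H1); see \eqref{arith}.

\begin{thm}\label{thmC}
Let $d\geq4$, let $L$ be large, and let $r$ be given by \eqref{example} with $\vt=0$. Let $u$ solve \eqref{eq} with $\cD=\partial_{xx}$ and $f=r(x)u(1-u)$. Then there are $0<C_1<C_2$ such that
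\[
\lim_{t\to\infty}\ \sup_{x\geq c^*t-C_1t^{\frac{d-3}{d-1}}}u(t,x)=0,\qquad
\lim_{t\to\infty}\ \sup_{0\leq x\leq c^*t-C_2t^{\frac{d-3}{d-1}}}|u(t,x)-1|=0 .
\]
\end{thm}

\begin{rem}
For every $d$, \eqref{cond} holds if $\mu_0=0$, or after a large constant is added to $r$. It is the condition of \cite[Theorem 1.5]{NR}. We do not describe all the media in which it fails, and Theorem \ref{thmC} concerns random dispersal only.
\end{rem}

\begin{rem}
The threshold can be understood as follows. Intervals whose principal eigenvalue is within $\ep$ of $\lambda_1$ have density about $\ep^{(d-1)/2}$ or more, and each adds about $1/\ep$ to the crossing time, whose mean per unit length is $\mu_1$. The sum over dyadic $\ep$ diverges when $d\leq3$. In Theorem \ref{thmC} the front advances by colonizing such intervals. The best one within distance $t$ has $\ep\approx t^{-2/(d-1)}$, and the delay is $\ep t$.
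\end{rem}

\section{Properties of the decaying eigenfunctions}

The symmetry of $\cL$ gives the identity
\begin{equation}\label{id}
q_\gamma(\chi w)=\int\chi^2w\,(\gamma-\cL)w+\mathcal E_w(\chi),
\end{equation}
where $\mathcal E_w(\chi)$ equals $\frac12\iint K(x,y)(\chi(x)-\chi(y))^2w(x)w(y)$ in case (N) and $\int a\chi'^2w^2$ in case (R). We use two classical consequences. If $\sum\chi_j^2=1$, we have the IMS formula
\begin{equation}\label{ims}
q(w)=\sum q(\chi_jw)-\sum\mathcal E_w(\chi_j).
\end{equation}
For a standard partition with supports of length $\ell$, the last sum is $O(\ell^{-2})\|w\|^2$. If $w>0$, we have Picone's inequality for compactly supported $\psi$:
\begin{equation}\label{picone}
q_\gamma(\psi)\geq\int\psi^2\,\frac{(\gamma-\cL)w}{w}.
\end{equation}

Write $I_z=(z-1,z]$. In case (N), fix $\Delta\in(0,1)$ such that $K\geq c$ for $|x-y|\leq\Delta$; functions are then locally bounded and measurable, and equations hold at every point. Part (ii) below is a Harnack inequality in the spirit of \cite{Co}.

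\begin{lemma}\label{mp}
Let $\gamma>\lambda_1$.\\
(i) If $w,\cL w\in L^2(z,\infty)$, $(\gamma-\cL)w\geq0$ on $(z,\infty)$ and $w\geq0$ on $I_z$, then $w\geq0$ on $(z,\infty)$.\\
(ii) If $w\geq0$ on $\R$ and $0\leq(\gamma-\cL)w\leq M$ on $[z-2,z+2]$, then $w(x)\leq C(w(x')+M)$ for $x,x'\in[z-1,z+1]$. The constant is independent of $z,\theta$ and stays bounded as $\gamma\downarrow\lambda_1$.
\end{lemma}

\begin{proof}
In case (N) we have $\lambda_1>\sup(r-b)$. Indeed, choose a phase for which $r-b$ is maximal at $0$. The Rayleigh quotient of $\one_{[-\ep,\ep]}$ is then at least $\sup(r-b)-C\ep^2+c\ep$.

(i) Testing with $\psi=w^-\one_{(z,\infty)}$ gives $q_\gamma(\psi)\leq0$. So $\psi=0$ almost everywhere, and then everywhere by the inequality for $w$.

(ii) This is classical in case (R). In case (N), $w(x')\geq c\int_{x'-\Delta}^{x'+\Delta}w$ on $[z-2,z+2]$. Iterating finitely many times gives $w(x')\geq c\int_{z-2}^{z+2}w$. On the other hand, $(\gamma+b-r)w(x)\leq C\int_{z-2}^{z+2}w+M$.
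\end{proof}

\begin{lemma}\label{exist}
For $\gamma>\lambda_1$ there is a continuous $\phi>0$ with $\cL\phi=\gamma\phi$ and $\phi(x)\leq Ce^{-c(x-z)}\phi(z)$ for all $x\geq z$.
\end{lemma}

\begin{proof}
Let $w_n=(\gamma-\cL)^{-1}\one_{I_{-n}}>0$ and $z\geq5-n$. Take $\chi=0$ on $(-\infty,z]$ and $\chi=1$ on $[z+1,\infty)$. By \eqref{id} and Lemma \ref{mp}(ii), $(\gamma-\lambda_1)\|\chi w_n\|^2\leq Cw_n(z)^2$. Hence $\int_z^\infty w_n^2$ is comparable to $w_n(z)^2$, and so decays exponentially in $z$, uniformly in $n$. By the equation, the functions $w_n/w_n(0)$ are locally equicontinuous. Any limit has the required properties.
\end{proof}

Define the Markov generator $Qv=\phi^{-1}(\cL-\gamma)(\phi v)$. In the two cases it is
\[
Qv=\int K_\gamma(x,x')\big(v(x')-v(x)\big)dx',\qquad Qv=\phi^{-2}(a\phi^2v')',
\]
where $K_\gamma(x,x')=K(x,x')\phi(x')/\phi(x)$ is comparable to $K$. Let $X$ be the Banach space of continuous functions with $v(0)=0$ and norm $\sup_{|x-x'|\leq1}|v(x)-v(x')|$ in case (N). In case (R), let it consist of the $C^2$ functions with $v(0)=0$ and norm $\|v'\|_\infty+\|v''\|_\infty$.

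\begin{lemma}\label{iso}
$Q:X\to C_b(\R)$ is an isomorphism.
\end{lemma}

\begin{proof}
In case (R), the solution of $Qv=g$ is given by $a\phi^2v'=-\int_x^\infty g\phi^2$.

In case (N), set $R_zg=\phi^{-1}(\gamma-\cL)^{-1}(\one_{(z,\infty)}\phi g)$. Then $QR_zg=-g$ on $(z,\infty)$. Lemma \ref{exist} gives $\|\phi R_zg\|\leq C\phi(z)\|g\|_\infty$, so the equation gives $|R_zg|\leq C\|g\|_\infty$ on $[z-1,z+1]$. We claim that if $\phi v\in L^2(z,\infty)$, then
\begin{equation}\label{oscil}
\osc_{I_{z+1}}v\leq(1-c)\osc_{I_z}v+C\sup_{x>z}|Qv| .
\end{equation}
Replacing $v$ by $v+R_zQv$, we may assume that $Qv=0$ on $(z,\infty)$ and that $0\leq v\leq1$ on $I_z$. By Lemma \ref{mp}(i), $0\leq v\leq1$ on $(z,\infty)$, and therefore $v(x)\geq c\int_{x-\Delta}^xv$ there. By iteration, $v\geq c\int_{z-\Delta/2}^zv$ on $I_{z+1}$. The same holds for $1-v$, and \eqref{oscil} follows.

Taking the supremum over $z$ gives $\|v\|_X\leq C\|Qv\|_\infty$ for $v\in X$. Given $g\in C_b(\R)$, let $v_n=-R_{-n}g$. For integers $j\geq-n$, \eqref{oscil} gives $\osc_{I_j}v_n\leq C$ and $\osc_{I_j}(v_{n+1}-v_n)\leq C(1-c)^{j+n}$. Since $v_n$ is continuous on $(-n,\infty)$, the functions $v_n-v_n(0)$ converge locally uniformly to some $v\in X$ with $Qv=g$.
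\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Step 1: Uniqueness. In case (R) it follows from the constancy of the Wronskian. In case (N), let $\phi v$ be another solution. Lemma \ref{mp} gives $\sup_{I_z}v\leq C\inf_{I_z}v\leq Cv(0)$ for $z<0$, and then $v\leq Cv(0)$ on $\R$. So $v$ is constant by Lemma \ref{iso}.

Step 2: Smoothness. Let $w_{\gamma,\theta}=\ln(\phi/\phi(0))\in X$. The map $(w,\gamma,\theta)\mapsto e^{-w}\cL e^w-\gamma$ is smooth from $X\times\R\times\T^d$ to $C_b(\R)$, and its derivative in $w$ at $w_{\gamma,\theta}$ is $Q$. If $w$ is close to $w_{\gamma,\theta}$ in $X$, then $e^w$ still decays exponentially. By the implicit function theorem and Step 1, $w_{\gamma,\theta}\in X$ is smooth in $(\gamma,\theta)$.

Step 1 also gives $w_{\gamma,\theta}(x)=w_{\gamma,\theta}(x+\xi)-w_{\gamma,\theta+\omega x}(\xi)$. Averaging in $\xi$ against a test function shows that $w$ is smooth in $(\gamma,\theta,x)$. Thus $w_{\gamma,\theta}'(x)=-M_\gamma(\theta+\omega x)$ with $M$ smooth. Put $\mu(\gamma)=\int M_\gamma$, which is positive by Lemma \ref{exist}. By (H1), Fourier series give a smooth solution of $\omega\cdot\nabla\ln\Phi_\gamma=\mu(\gamma)-M_\gamma$.

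Step 3: The function $\mu$. Define
\[
T=-\partial_\gamma\ln\phi_\gamma=\mu'x+O(1),\qquad S=\partial_\gamma^2\ln\phi_\gamma=-\mu''x+O(1).
\]
Differentiating $e^{-w}\cL e^w=\gamma$ twice in $\gamma$, we obtain
\begin{equation}\label{TS}
QT=-1,\qquad QS=-\Gamma,
\end{equation}
where $\Gamma=\int K_\gamma(x,x')(T(x')-T(x))^2dx'$ in case (N) and $\Gamma=2aT'^2$ in case (R). We have $c\leq\Gamma\leq C$. The lower bound follows from $QT=-1$ and the Cauchy--Schwarz inequality in case (N), and from $a\phi^2T'=\int_x^\infty\phi^2$ in case (R).

For small $\ep>0$ we thus have $Q(T-\ep x)\leq0$ and $Q(S-\ep x)\leq0$. By Lemma \ref{mp}(i), both functions are bounded below on $(0,\infty)$. Hence $\mu'>0>\mu''$. Finally, at a phase minimizing $\Phi_\gamma$ we have $\gamma\geq(\cL e^{-\mu x})(0)\geq c\mu^2-C$.
\end{proof}

\section{Proof of the convergence to the critical front}

We will use the comparison principle in moving intervals and half-lines, for functions bounded on bounded time intervals. In case (N), the \emph{boundary} of such a region means the points outside it within spatial distance $1$. The principle then follows from Gronwall's lemma for the supremum of the positive part, and needs no continuity in $x$.

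\subsection{Two lemmas}

The first lemma does not use \eqref{cond}.

\begin{lemma}\label{hair}
For each $\eta\in(0,1)$ there is $\tau>0$, independent of $\theta$, with the following property. If a solution $0\leq u\leq1$ satisfies $u(t_0,\cdot)\geq\eta$ on $[x_0-1,x_0+1]$, then $u\geq1-\eta$ for $t\geq t_0+\tau$, $|x-x_0|\leq2$.
\end{lemma}

\begin{proof}
Changing the phase, we may take $t_0=x_0=0$. The top of the Dirichlet spectrum of $\cD$ on $(-\ell,\ell)$ is at least $-C\ell^{-2}$. For large $\ell$ it is a simple isolated eigenvalue, because in case (N) the essential spectrum lies in $(-\infty,-\inf b]$. Its normalized positive eigenfunction $\psi_\theta$ is continuous on $(-\ell,\ell)$ and depends continuously on $\theta$.

For small $\ep$, the function $\ep\psi_\theta$ extended by zero is a subsolution, and it lies below $u(1,\cdot)$. The solution starting from it increases to a stationary solution $0<P\leq1$. By \eqref{picone}, $\int\chi^2f(x,P)/P\leq\mathcal E_1(\chi)$ for every cutoff $\chi$. The right side tends to $0$ for wider and wider cutoffs, so $P=1$. Dini's theorem makes the convergence uniform on $\T^d\times[-2,2]$.
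\end{proof}

In the rest of this section we assume \eqref{cond}, and $Q,T,S,\Gamma$ refer to $\gamma^*$. We introduce corrected coordinates, as is usual in homogenization \cite{Ko}. With $\sigma=-\mu''/\mu'$, set
\[
y=\sqrt{2/\sigma}\,(T(x)-t),\qquad s=t+S(x)/\sigma-T(x)+C_0,\qquad E=e^{\gamma^*t}\phi_{\gamma^*}(x).
\]
Then $s-t$ is bounded, and we choose $C_0$ so that $s\geq t$. With $\nu=\gamma^*\sqrt{\sigma/2}$ we have $\nu y=p^*(x-c^*t)+O(1)$ and $E\asymp e^{-\nu y}$. Both $y$ and $E$ are continuous functions of $(x-c^*t,\theta+\omega x)$.

Let $\cP=\partial_t-Q$. If $u,u_1,u_2$ are solutions and $v=u/E$, $v_i=u_i/E$, then (H2) gives
\begin{equation}\label{v}
-CEv^2\leq\cP v\leq0,\qquad\cP(v_1-v_2)\leq0\ \text{ where }v_1>v_2 .
\end{equation}

\begin{lemma}\label{taylor}
Let $\beta=\Gamma/\sigma$, so that $c\leq\beta(x)\leq C$. For smooth $G$,
\[
\cP[G(s,y)]=\beta\,(G_s-G_{yy})+O\big(\sup(|G_{ss}|+|G_{sy}|+|G_{yyy}|)\big),
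\]
where the supremum is over a ball of fixed radius around $(s,y)$. Moreover $\cP e^{-\nu y/2}\leq-ce^{-\nu y/2}$.
\end{lemma}

\begin{proof}
By \eqref{TS}, $\cP y=0$, $\cP s=\beta$ and $\cP y^2=-2\beta$. Both claims follow from Taylor's formula, since $s$ and $y$ are Lipschitz in $x$.
\end{proof}

\subsection{Proof of the first part of Theorem \ref{thmA}}

After a translation in $z$, the required behavior reads $u\sim yE$ as $y\to+\infty$.

Step 1: Uniqueness and monotonicity. Let $u_1,u_2$ be entire solutions with values in $[0,1]$ and this behavior. For $\ep>0$ let $w=(u_1(t,x)-u_2(t+\ep,x))/E$. Then $w\leq0$ for large $y$, and $w\leq Ce^{\nu y}$. For large $\ell$, Lemma \ref{taylor} gives $\cP\cos(y/\ell)\geq c\ell^{-2}$ on $|y|<\ell$. By \eqref{v} and comparison in this strip,
\[
w\leq Ce^{-\nu\ell}+Ce^{-c(t-t_0)/\ell^2}\cos(y/\ell)\qquad(t\geq t_0).
\]
Let $t_0\to-\infty$ and then $\ell\to\infty$. We get $u_1(t,x)\leq u_2(t+\ep,x)$, which gives both assertions.

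Step 2: Existence. Let $\overline u=1$ for $y\leq0$ and $\overline u=\min\{1,(y+M)E\}$ for $y>0$. Let $\underline u=0$ for $y\leq M-1$ and $\underline u=(y-M+e^{-\nu y/2})^+E$ for $y>M-1$. For large $M$ these are ordered continuous super- and subsolutions. Indeed, $(y+M)E$ solves the linear equation and exceeds $1$ on the boundary of $\{y>0\}$. The function $y-M+e^{-\nu y/2}$ is negative on the boundary of $\{y>M-1\}$, and $CEy^2\leq ce^{-\nu y/2}$ in this region.

The solutions starting from $\overline u$ and $\underline u$ at time $t_0$ converge monotonically, as $t_0\to-\infty$, to entire solutions lying between $\underline u$ and $\overline u$. By Step 1 the two limits are the same function $u^*$. By translation, $u^*=U(x-c^*t,\theta+\omega x)$. The function $U$ is both a decreasing and an increasing limit of continuous functions, so it is continuous.

Since $u^*\geq\underline u\geq c$ on an interval of length $2$ moving with speed $c^*$, Lemma \ref{hair} gives $U(-\infty,\cdot)=1$ uniformly.\qed

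\medskip
From $u^*\leq\overline u$ and the equation, with interior estimates in case (R), we also obtain
\begin{equation}\label{ut}
|u^*_t|\leq C\min\{1,(1+|y|)E\}.
\end{equation}

\subsection{Homogenization at the leading edge}

Let $u$ solve \eqref{eq} and $v=u/E$. For every $\gamma>\lambda_1$, $u\leq C_\gamma e^{\gamma t}\phi_\gamma$. So $v$ is bounded, and it decays exponentially in $x$ at each fixed time. Following \cite{HNRR1,HNRR2}, we compare $v$ with the self-similar solution of the Dirichlet heat equation. Set
\begin{gather*}
\xi=y/\sqrt s,\qquad h(\xi)=\xi e^{-\xi^2/4},\qquad g(\xi)=(1+\xi^2)^{-2},\\
Y=s^{-1}h,\qquad Z=s^{-1}\big[Bh+(t_0/s)^{1/3}(g-Bh)\big].
\end{gather*}
At $t=t_0$ we have $Z=(1+O(1/t_0))s^{-1}g$.

\begin{lemma}\label{barrier}
There is $B>0$ with the following property. Given $\kappa\geq0$ and $\eta>0$, for all large $t_0$ and all $M\geq1$, each of the inequalities
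\[
v\leq M(\kappa Y+\eta Z)\ \text{ in }\{y>-t^{1/10}\},\qquad Mv\geq\kappa Y-\eta Z\ \text{ in }\{y>t^{1/10}\}
\]
holds for all $t\geq t_0$ if it holds at $t=t_0$.
\end{lemma}

\begin{proof}
Let $\mathcal M_j\varphi=-\varphi''-\xi\varphi'/2-j\varphi$. For $\varphi\in\{g,h\}$, Lemma \ref{taylor} gives
\[
\cP[s^{-j}\varphi(\xi)]=s^{-j-1}\big(\beta\mathcal M_j\varphi+O(s^{-1/2})g\big).
\]
We have $\mathcal M_1h=0$ and $\mathcal M_{4/3}h=-h/3$. The ratio $\mathcal M_{4/3}g/g$ equals $8/3$ at $0$ and tends to $2/3$ at infinity. So for large $B$ there is $\xi_0>0$ such that $\mathcal M_{4/3}(g-Bh)\geq g/3$ on $[-\xi_0,\infty)$. For large $t_0$ it follows that
\[
\cP Z\geq cs^{-7/3}g,\qquad|\cP Y|\leq Cs^{-5/2}g\qquad\text{in }\{t\geq t_0,\ y>-t^{1/10}\}.
\]
In $\{y>t^{1/10}\}$ we also have $E(|Y|+|Z|)\leq s^{-3}g$. Thus $\cP(\kappa Y+\eta Z)\geq0\geq\cP v$ in the first region, and $(\cP+CE)(\kappa Y-\eta Z)\leq0\leq(\cP+CE)v$ in the second.

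On both boundaries, $|Y|\leq Cs^{-7/5}$ and $Z\geq s^{-4/3}/2$. Since $0\leq v\leq Ce^{\nu y}$, the inequalities hold there, and the comparison principle applies.
\end{proof}

Apply the lemma with $\kappa=2B$, $\eta=1$ and a fixed $t_0$. For large $M$ both inequalities hold at $t_0$, because $v(t_0,\cdot)$ is positive and decays exponentially, while $2BY-Z<0$ for large $\xi$. Together with $0\leq v\leq Ce^{\nu y}$, this yields
\begin{equation}\label{apriori}
ch-Ct^{-1/3}g\leq tv\leq Ch^++Ct^{-1/3}g\qquad\text{for large $t$ and all $x$}.
\end{equation}

To identify the limit of $tv$ we need compactness on the scale $\sqrt t$. The next lemma supplies it, although the nonlocal equation has no smoothing effect.

\begin{lemma}\label{lip}
For $w\in C_b(\R)$ and $\tau\geq1$,
\[
|e^{\tau Q}w(x)-e^{\tau Q}w(x')|\leq C(1+|x-x'|)\,\tau^{-1/2}\|w\|_\infty .
\]
\end{lemma}

\begin{proof}
In case (N), write $Q=\Lambda(\Pi-1)$ with a constant $\Lambda$ and a Markov operator $\Pi$. If $N$ is a Poisson variable with mean $\Lambda\tau$, then $Qe^{\tau Q}=\tau^{-1}\mathbb E[(N-\Lambda\tau)\Pi^N]$. Hence $\|Qe^{\tau Q}w\|_\infty\leq(\Lambda/\tau)^{1/2}\|w\|_\infty$, and Lemma \ref{iso} gives the result.

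In case (R), let $X_t,X'_t$ be independent diffusions with generator $Q$ starting from $x,x'$. Then $T(X_t)-T(X'_t)$ is a continuous martingale with quadratic variation at least $ct$. As $c\leq T'\leq C$, the diffusions meet before time $\tau$ with probability at least $1-C|x-x'|\tau^{-1/2}$. Coupling them at that time gives the result.
\end{proof}

\begin{lemma}\label{limit}
There is $\kappa>0$ such that $t^{3/2}v/y\to\kappa$ as $t\to\infty$, uniformly when $y-t^{1/4}$ stays bounded.
\end{lemma}

\begin{proof}
Define $V_n(\tau,\zeta)=nv(n\tau,x)$, where $p^*(x-c^*n\tau)=\nu\sqrt n\,\zeta$. Then $y/\sqrt n=\zeta+O(n^{-1/2})$.

Step 1: Compactness. Fix $\zeta_0>0$ and $\eta\in(0,1/2)$. For large $t$, let $t_1=(1-\eta)t$, and let $\tilde v$ solve $\cP\tilde v=0$ with $\tilde v(t_1)=v(t_1)$. By \eqref{apriori}, $0\leq\tilde v-v\leq C/t$. Let $y_0\geq\zeta_0\sqrt t$. In the strip $|y-y_0|<y_0/2$ we have $\cP(\tilde v-v)\leq Ce^{-\nu y_0/2}$. Comparison in this strip gives, at times $t'\in[t_1,t]$,
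\[
\tilde v-v\leq Ct^{-1}y_0^{-2}\big[(y-y_0)^2+(1+2\sup\beta)(t'-t_1)\big].
\]
Combining this with Lemma \ref{lip}, we find that in $\{y\geq\zeta_0\sqrt t\}$
\[
t|v(t,x)-v(t,x')|\leq C\eta\zeta_0^{-2}+C(1+|x-x'|)(\eta t)^{-1/2}.
\]
By \eqref{apriori} and the Arzel\`a--Ascoli argument, there is a subsequence along which $V_n(1/j,\cdot)$ converges uniformly on $\R$ for every integer $j\geq1$. The limits $V^j$ are continuous and satisfy $0\leq V^j(\zeta)\leq Cjh^+(\sqrt j\zeta)$.

Step 2: $V^1=\kappa h^+$ for some $\kappa>0$. Let $G$ solve $G_\tau=G_{\zeta\zeta}$ for $\tau\geq1/j$, with an odd datum in $C_c^\infty(\R)$ within $\ep$ of $V^j$ on $(0,\infty)$. Consider $nv-G(s/n,y/\sqrt n)$ in $\{n/j\leq t\leq n,\ y>t^{1/10}\}$. Its image under $\cP$ is $O(n^{-3/2})$ by Lemma \ref{taylor} and \eqref{v}. Its modulus is at most $\ep+o(1)$ initially and, by \eqref{apriori}, on the boundary. So it is at most $\ep+o(1)$ throughout. Therefore
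\[
V^1(\zeta)=\int_0^\infty p_{1-1/j}(\zeta,\zeta')V^j(\zeta')\,d\zeta',
\]
where $p_\tau$ is the Dirichlet heat kernel of the half-line. The measures $\zeta'V^j(\zeta')d\zeta'$ have bounded mass and concentrate at $0$ as $j\to\infty$. The ratio $p_\tau(\zeta,\zeta')/\zeta'$ is bounded for $\tau\geq1/2$, and tends to $h(\zeta)/(2\sqrt\pi)$ as $(\tau,\zeta')\to(1,0)$. Hence $V^1=\kappa h^+$, and $\kappa>0$ by \eqref{apriori}.

Step 3: Conclusion. By Step 2 and \eqref{apriori}, $\sup_x|nv(n,x)-\kappa h^+|/g\to0$ along the subsequence. Given $\eta>0$, we can therefore apply Lemma \ref{barrier} with $M=1$ and $t_0=n$ for one large $n$. We get $|v-\kappa Y|\leq\eta Z$ for $t\geq t_0$, $y>t^{1/10}$. For $y=t^{1/4}+O(1)$ we have $Y\sim yt^{-3/2}$ and $Z/Y\to B$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thmA}}

We match $u$ with the front as in \cite{NRR}. Let $e^{\gamma^*\tau_\infty}=\kappa$ and
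\[
u^\ep(t,x)=u^*\Big(t-\frac{3}{2\gamma^*}\ln t+\tau_\infty+\ep,\ x\Big).
\]
For $y=t^{1/4}+O(1)$ we have $u^\ep/E\sim e^{\gamma^*\ep}\kappa yt^{-3/2}$. Fix $\ep>0$, and let $w$ be either $(u-u^\ep)/E$ or $(u^{-\ep}-u)/E$. Consider the strip $|y|<t^{1/4}$ for large $t$. On its right boundary $w\leq0$ by Lemma \ref{limit}, and on its left boundary $w\leq Ce^{-\nu t^{1/4}}$. Inside, (H2) and \eqref{ut} give $\cP w\leq Ct^{-9/4}$ where $w>0$. On the other hand, Lemma \ref{taylor} gives
\[
\cP\big[s^{-7/4}\cos(ys^{-1/4})\big]\geq ct^{-9/4}.
\]
Hence $w\leq C_\ep t^{-7/4}$ in the strip.

Let $X(t)=c^*t-\frac{3}{2p^*}\ln t$ and fix $M$. For $x\geq X(t)-M$ we have $E\leq C_Mt^{3/2}$. For $y\geq t^{1/4}$, both $u$ and $u^0$ tend to $0$. Also $|u^{\pm\ep}-u^0|\leq C\ep$ by \eqref{ut}. It follows that $u-u^0\to0$ uniformly in $x\geq X(t)-M$.

In particular, for some $M_0$ and all large $t$, $u\geq1/2$ on the interval of length $2$ centered at $X(t)-M_0$. This interval passes over every large $x$. By Lemma \ref{hair}, $u$ is uniformly close to $1$ on $[0,X(t)-M]$ when $M$ and $t$ are large, and so is $u^0$. This proves part 2).\qed

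\section{Few frequencies and many frequencies}

\subsection{An auxiliary lemma}

\begin{lemma}\label{trap}
There is $C$ such that, for each $\rho\in(0,1)$, some $\theta_\rho\in\T^d$ has the following property. If $|\theta+\omega x-\theta_\rho|\leq\rho$, then $[x,x+1/\rho]$ supports a function $\psi\neq0$ with $q(\psi)\leq C\rho^2\|\psi\|^2$.
\end{lemma}

We call such an interval a \emph{$\rho$-trap}.

\begin{proof}
Write $q^\theta$ to indicate the phase. By \eqref{ims} and a translation, there are $\theta_\rho$ and $\psi$ supported in $[0,1/\rho]$ with $\|\psi\|=1$ and $q^{\theta_\rho}(\psi)\leq C\rho^2$. In case (R) this implies $\|\psi'\|\leq C$. So in both cases the second derivatives of $\theta\mapsto q^\theta(\psi)$ are bounded independently of $\rho$. For $|\zeta|\leq\rho$ we get $q^{\theta_\rho+\zeta}(\psi)+q^{\theta_\rho-\zeta}(\psi)\leq C\rho^2$, and both terms are nonnegative.
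\end{proof}

\subsection{At most three frequencies}

\begin{proof}[Proof of Theorem \ref{thmB}]
Step 1: For a sequence $\rho\to0$, there are families of disjoint $\rho$-traps in $(0,\infty)$ with density (number per unit length) equal to $c_1\rho^2$, where $c_1>0$ is fixed.

This is clear for $d=1$. For $d\geq2$, consider the points $x$ at which $\theta+\omega x$ and $\theta_\rho$ have the same first coordinate. They form an arithmetic progression, along which the other coordinates rotate by $\alpha'=(\omega_2,\dots,\omega_d)/\omega_1$. By equidistribution, the points with $|\theta+\omega x-\theta_\rho|\leq\rho$ have density $c\rho^{d-1}\geq c\rho^2$.

Let $n_1<n_2$ be successive integers at which $|n\alpha'|$ reaches a new strict minimum, and let $k_i\in\Z^{d-1}$ be nearest to $n_i\alpha'$. Then $n_2k_1\neq n_1k_2$, so $1\leq|n_2k_1-n_1k_2|\leq2n_2|n_1\alpha'|$. For $\rho=|n_1\alpha'|/3$, two of the points above are at least $n_2\geq1/(6\rho)$ steps apart. So the corresponding traps have bounded overlap, and we can select the required family.

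Step 2: Let $I$ be a $\rho$-trap with $\rho$ small, and $\lambda_1<\gamma\leq\lambda_1+\rho^2$. Set $g_I=\phi_\gamma^{-1}(\gamma-\cL)^{-1}(\one_I\phi_\gamma)>0$. Then $g_I\geq c_2\rho^{-2}$ to the right of $I$, with $c_2$ independent of $\rho$ and $\gamma$.

Indeed, \eqref{picone} with $w=\phi_\gamma g_I$ gives $\int\psi^2/g_I\leq C\rho^2\|\psi\|^2$. So $g_I(x_0)\geq c\rho^{-2}$ at some $x_0\in I$. Lemma \ref{mp}(ii) extends this bound to $I_{x_0}$, with a smaller constant. Lemma \ref{mp}(i) then extends it to $(x_0,\infty)$.

Step 3: Fix $N$, and choose small scales $\rho_1>\dots>\rho_N$ from Step 1 with $6\sum_{j>i}\rho_j\leq\rho_i^2$. For $j>i$, a $\rho_j$-trap meets at most $3/\rho_j$ traps of the $i$-th family. Discard from each family the traps which meet a later family. The remaining traps are disjoint, and those of the $i$-th family have lower density at least $c_1\rho_i^2/2$.

Let $\lambda_1<\gamma\leq\lambda_1+\rho_N^2$, and let $G$ be the sum of the $g_I$ over the remaining traps contained in $(0,\ell)$. By Step 2, $G(\ell)\geq(c_1c_2N/2-o(1))\ell$ as $\ell\to\infty$. On the other hand, $QG\geq-1=QT$, and on $I_0$
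\[
G\leq\phi_\gamma^{-1}(\gamma-\cL)^{-1}(\one_{(0,\infty)}\phi_\gamma)\leq C_\gamma .
\]
Lemma \ref{mp}(i) gives $G(\ell)\leq T(\ell)+C_\gamma=\mu'(\gamma)\ell+O(1)$. Hence $\mu_1\geq c_1c_2N/2$ for every $N$.
\end{proof}

\subsection{Four or more frequencies: the spectral edge}

From now on $\cL=\partial_{xx}+r^\vt$ with $r^\vt$ as in \eqref{example}, and $m=d-1\geq3$. The numbers $1,\alpha_1,\dots,\alpha_m$ form a basis of a real number field. By the norm inequality and the transference theorems \cite[Chapter V]{Ca}, for nonzero $k\in\Z^m$ and $n\in\Z$,
\begin{equation}\label{arith}
\operatorname{dist}(k\cdot\alpha,\Z)\geq c|k|^{-m},\qquad|n\alpha|\geq c|n|^{-1/m},
\end{equation}
and any $N$ consecutive points $\vt+n\alpha$ are $CN^{-1/m}$-dense in $\T^m$. Put $\kappa=\sqrt{\lambda_1-r_0}$. Taking $\vt=0$ shows that $E_W\leq\kappa^2\leq1$.

The next lemma is the key estimate. Its proof is an induction on scales of the kind used in localization theory; compare \cite{FSW,GSV}.

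\begin{lemma}\label{gap}
There is $c_0>0$ such that, for all large $L$, all $\vt$ and all $\rho\in(0,1]$,
\[
q(\psi)\geq c_0\rho^2\|\psi\|^2
\]
whenever $\psi\in H^1(\R)$ vanishes at every $nL$ with $|\vt+n\alpha|<\rho$.
\end{lemma}

\begin{proof}
We choose $c_0$ small, then $\rho_0$ small, then $L$ large. The constants $c,C$ do not depend on these choices.

Step 1: The case $\rho\geq\rho_0$. Suppose that $\varphi$ is supported in $|x-nL|<L-1$. The definition of $E_W$ and the inequality $\int_{-1}^1w^2\leq\frac34\|w'\|^2+6w(0)^2$ give
\begin{equation}\label{well}
\begin{aligned}
q(\varphi)&\geq E_W\big(1-V(\vt+n\alpha)\big)\|\varphi\|^2,\\
q(\varphi)&\geq\tfrac14\|\varphi'\|^2+E_W\|\varphi\|^2-6\varphi(nL)^2 .
\end{aligned}
\end{equation}
Since $1-V(\vt)\geq c|\vt|^2$, \eqref{ims} yields $q(\psi)\geq(c\rho^2-CL^{-2})\|\psi\|^2$. This proves the lemma for $\rho\geq\rho_0$.

Now let $\rho<\rho_0$, and assume that the lemma holds for all radii in $[2\rho,1]$. Set $I=(-L\rho^{-2},L\rho^{-2})$ and $\varpi(x)=1+|x|/L$. In Steps 2 and 3 we take $|\vt|\leq2\rho$.

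Step 2: For $\varphi\in H_0^1(I)$ with $\varphi(0)=0$,
\begin{equation}\label{hardy}
q(\varphi)\geq cc_0\int\varpi^{-2/m}\varphi^2 .
\end{equation}
Indeed, for $1\leq|n|\leq\rho^{-2}$ we have $|\vt+n\alpha|\geq c|n|^{-1/m}\geq2\rho$, by \eqref{arith} and $m>2$. Apply \eqref{ims} with $\chi_j$ supported where $\varpi\asymp2^j$ and with $|\chi_j'|\leq C2^{-j}/L$. The induction hypothesis gives $q(\chi_j\varphi)\geq cc_02^{-2j/m}\|\chi_j\varphi\|^2$. The error $CL^{-2}\int\varpi^{-2}\varphi^2$ is absorbed when $L$ is large.

Step 3: Let $D(\vt)=\min\{q(\varphi):\varphi\in H_0^1(I),\ \varphi(0)=1\}$. We claim that $D(\vt)\geq c|\vt|^2$.

Clearly $0\leq D\leq C$. If $\psi_\vt$ is the minimizer, then $q(\chi\psi_\vt)=\chi(0)^2D+\int\chi'^2\psi_\vt^2$ for Lipschitz $\chi$. Take first $\chi=x/L$ and use \eqref{hardy}. Take next a cutoff equal to $1$ on $|x|\leq L/2$ and use \eqref{well}. As $2-2/m\geq2/m$, we get
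\[
\int_{|x|\geq L/2}\varpi^{2/m}\psi_\vt^2\leq\frac{C\|\psi_\vt\|^2}{c_0L^2},\qquad
\|\psi_\vt\|_{H^1(-L/2,L/2)}^2\leq C+\frac{C\|\psi_\vt\|^2}{L^2}.
\]
Hence $\|\psi_\vt\|\leq C$. Since $\psi_\vt(0)=1$, we also get $\int W\psi_\vt^2\geq c$.

Let dots denote derivatives in $\vt$ along a unit vector, and let $\mathcal A$ be $\lambda_1-\cL$ with Dirichlet conditions on $I\setminus\{0\}$. Near $0$ we have $-\ddot V\geq c$ and $|\dot V|\leq C|\vt|$. By \eqref{hardy}, $\langle\varphi,\mathcal A^{-1}\varphi\rangle\leq Cc_0^{-1}\int\varpi^{2/m}\varphi^2$. Therefore
\[
\ddot D=-\int\ddot r\,\psi_\vt^2-2\langle\dot r\psi_\vt,\mathcal A^{-1}\dot r\psi_\vt\rangle\geq c-\frac{C\rho_0^2}{c_0}-\frac{C}{c_0^2L^2}\geq\frac c2 .
\]
The function $D$ is even, because $r^{-\vt}(x)=r^\vt(-x)$. As $D(0)\geq0$, the claim follows.

Step 4: The induction step. Let $\rho\leq|\vt|\leq2\rho$, and write $\varphi\in H_0^1(I)$ as $\varphi(0)\psi_\vt+\varphi_1$. By Steps 2 and 3,
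\begin{equation}\label{box}
q(\varphi)=\varphi(0)^2D+q(\varphi_1)\geq c\rho^2\varphi(0)^2+cc_0\rho^{4/m}\|\varphi_1\|^2\geq2c_0\rho^2\|\varphi\|^2,
\end{equation}
since $c_0,\rho_0$ are small and $4/m<2$.

Finally let $\vt$ and $\psi$ be as in the statement. By \eqref{ims}, cut $\psi$ into pieces of length $L\rho^{-2}$, with an error $C\rho^4\|\psi\|^2\leq c_0\rho^2\|\psi\|^2$. If a piece vanishes at every $nL$ with $|\vt+n\alpha|<2\rho$, the induction hypothesis applies to it. Otherwise it is supported in $nL+I$ for some $n$ with $\rho\leq|\vt+n\alpha|<2\rho$, and \eqref{box} applies after a translation. Summing over the pieces gives $q(\psi)\geq c_0\rho^2\|\psi\|^2$.
\end{proof}

The assumption $r_0<E_W$ is used in the next lemma. It gives $\lambda_1>2r_0$, the threshold found for localized heterogeneities in \cite{NRRZ}.

\begin{lemma}\label{edge}
For large $L$ we have $\lambda_1\mu_1<\mu_0$, so that $c^*=\lambda_1/\mu_0<1/\mu_1$. Moreover $|\mu''(\lambda_1+\ep)|\leq C\ep^{-1/2}$.
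\end{lemma}

\begin{proof}
Let $\cN(s)$ be the integrated density of states of $\lambda_1-\cL$, that is, the limiting number per unit length of Dirichlet eigenvalues below $s$. Lemma \ref{gap}, the min-max principle and equidistribution give $\cN(s)\leq Cs^{m/2}/L$ for $s\leq c_0$. Imposing Dirichlet conditions at the points $nL\pm1$ gives $\cN(s)\leq\pi^{-1}\sqrt{(s-\kappa^2)^+}+C/L$ for all $s$. Hence
\[
\cN(s)\leq\pi^{-1}\sqrt{(s-\kappa^2)^+}+CL^{-1}\min\{1,s^{3/2}\}\leq Cs^{3/2}.
\]
The Thouless formula \cite{JM} states that $\mu'(\lambda_1+\ep)=\int_0^\infty\cN(s)(s+\ep)^{-2}ds$. It gives the bound on $\mu''$, and also
\[
\mu'(\lambda_1+\ep)\leq\frac{1}{2\sqrt{\kappa^2+\ep}}+\frac{C}{L(1+\ep)} .
\]
Thus $\mu_1\leq1/(2\kappa)+o(1)$ as $L\to\infty$. Since $r\leq r_0+1$, we have $\mu(\lambda_1+L)\geq\sqrt{\kappa^2+L-1}$. Integrating the last display over $0<\ep<L$ then gives $\mu_0\geq\kappa-o(1)$. It remains to note that $\kappa-\lambda_1/(2\kappa)=(\kappa^2-r_0)/(2\kappa)\geq(E_W-r_0)/2$.
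\end{proof}

We now fix such an $L$, and allow constants to depend on it.

\begin{lemma}\label{fluct}
If $\ell\to\infty$ and $\ep\asymp\ell^{-2/m}$, then uniformly in $x$ and $\vt$
\[
\ln\frac{\phi_{\lambda_1+\ep}(x+\ell)}{\phi_{\lambda_1+\ep}(x)}=-\mu_0\ell-(\mu_1+o(1))\,\ep\ell .
\]
\end{lemma}

\begin{proof}
Let $\gamma=\lambda_1+\ep$. It suffices to show that $\osc\ln\Phi_\gamma=o(\ep^{1-m/2})$. By the Harnack inequality, we need only consider $\varphi(\vt)=\ln\Phi_\gamma(0,\vt)$. Set
\[
G_\ep(\vt)=L\mu(\gamma)+\varphi(\vt)-\varphi(\vt+\alpha)=-\int_0^L\frac{\phi_\gamma'}{\phi_\gamma}\,dx .
\]
The number $-\phi_\gamma'(x)/\phi_\gamma(x)$ is the minimum of $\int_x^\infty\psi'^2+(\gamma-r)\psi^2$ under the condition $\psi(x)=1$. This has two consequences for the Fourier coefficients $\widehat G_\ep(k)$.

First, $G_\ep$ is concave in $\ep$. Therefore
\begin{equation}\label{F1}
|\partial_\ep^2\widehat G_\ep(k)|\leq\|\partial_\ep^2G_\ep\|_{L^1}=L|\mu''|\leq C\ep^{-1/2}.
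\end{equation}
Second, the minimizer is $\chi-\mathcal A_x^{-1}(\gamma-\cL)\chi$, where $\chi$ is a fixed cutoff with $\chi(x)=1$ and $\mathcal A_x$ is the Dirichlet realization of $\gamma-\cL$ on $(x,\infty)$. Since $\operatorname{Re}r^{\vt+i\zeta}=r^\vt+O(|\zeta|^2)$, we have $\operatorname{Re}\mathcal A_x\geq\ep/2$ at the complex phases $\vt+i\zeta$ with $|\zeta|\leq c\sqrt\ep$. So $G_\ep$ is holomorphic and bounded by $C/\ep$ in this strip, and
\begin{equation}\label{F2}
|\widehat G_\ep(k)|\leq C\ep^{-1}e^{-c\sqrt\ep|k|}\qquad(0<\ep\leq2).
\end{equation}

Let $\eta=1/(2m)$ and $\ep_k=|k|^{-2/(1+\eta)}$. For $\ep_k\leq\ep\leq2$, \eqref{F2} is smaller than any power of $1/|k|$, uniformly in $\ep$. For $\ep<\ep_k$, we extrapolate linearly from $\ep_k$ and $2\ep_k$, and \eqref{F1} gives $|\widehat G_\ep(k)|\leq C\ep_k^{3/2}$.

By \eqref{arith}, the points $k\cdot\alpha$ with $|k|\leq N$ are $cN^{-m}$-separated modulo $1$. Hence $\sum_{0<|k|\leq N}\operatorname{dist}(k\cdot\alpha,\Z)^{-1}\leq CN^m\ln(2N)$. Summing over dyadic shells up to $N=\ep^{-(1+\eta)/2}$, we obtain
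\[
\osc\varphi\leq C\sum_{k\neq0}\frac{|\widehat G_\ep(k)|}{\operatorname{dist}(k\cdot\alpha,\Z)}\leq C+CN^{m-\frac{3}{1+\eta}}\ln N=O\big(\ep^{\frac54-\frac m2}|\ln\ep|\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Here $\vt=0$, so $r$ is even. Put $\sigma=1-2/m=(d-3)/(d-1)$.

\begin{proof}[Proof of the first limit]
It suffices to show that $u(t,x)\to0$ as $x\to\infty$, uniformly for $t\leq x/c^*+cx^\sigma$.

Let $x_0\geq0$ lie to the right of the support of $u_0$, and let $I=(x_0,Bx)$, where $B$ is a large constant. By Lemma \ref{gap} and \eqref{arith}, the Dirichlet eigenvalues $E_1>E_2>\cdots$ of $\cL$ on $I$ are at most $\lambda_1-\delta$, with $\delta=cx^{-2/m}$. For $\gamma>\lambda_1-\delta$, let $\psi_\gamma>0$ solve $\cL\psi=\gamma\psi$ in $I$ with $\psi(x_0)=1$ and $\psi(Bx)=0$. Put $H(\gamma)=\ln\psi_\gamma(x)$. We have $u(t,x_0)\leq1$ and $u(t,Bx)\leq Ce^{Ct-Bx}$. So, if $B$ is large, comparison in $I$ gives
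\begin{equation}\label{upper}
u(t,x)\leq e^{\gamma t+H(\gamma)}+o(1)\qquad\text{for }t\leq2x/c^* .
\end{equation}

For $\gamma>\lambda_1$, the maximum principle and the evenness of $r$ give
\[
0\leq\phi_\gamma(x)-\phi_\gamma(x_0)\psi_\gamma(x)\leq\phi_\gamma(Bx)\,\phi_\gamma(-x)/\phi_\gamma(-Bx).
\]
If $\gamma=\lambda_1+\ep$ with $\ep\asymp\delta$, the right side is $o(\phi_\gamma(x))$ by Lemma \ref{fluct}. The same lemma then gives
\begin{equation}\label{Hplus}
H(\lambda_1+\ep)=-\mu_0x-(\mu_1+o(1))\,\ep x .
\end{equation}

We continue this expansion below $\lambda_1$. Let $E_i'\leq E_i$ be the Dirichlet eigenvalues on $(x,Bx)$. The number $\psi_\gamma(x)$ is the quotient of the characteristic functions of the two Dirichlet problems, which are entire of order $1/2$ in $\gamma$. Hadamard's factorization gives
\[
-H'(\gamma)=\sum_i\frac{E_i-E_i'}{(\gamma-E_i)(\gamma-E_i')} .
\]
Let $\ep=\eta\delta$ with $\eta$ small and fixed. All terms are nonnegative, and each varies by a factor at most $1+C\eta$ on $|\gamma-\lambda_1|\leq2\ep$. By \eqref{Hplus}, the mean of $-H'$ on $[\lambda_1+\ep,\lambda_1+2\ep]$ is $(\mu_1+o(1))x$. Hence
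\[
H(\lambda_1-\ep)\leq-\mu_0x+(\mu_1+C\eta+o(1))\,\ep x .
\]
Take $\gamma=\lambda_1-\ep$ in \eqref{upper}. For $t\leq x/c^*+\tau$ with $\tau\geq0$, the exponent is at most
\[
\lambda_1\tau-\big(1/c^*-\mu_1-C\eta-o(1)\big)\ep x .
\]
We have $1/c^*>\mu_1$ and $\ep x\asymp x^\sigma$. So the exponent tends to $-\infty$ if $\eta$ is small and $\tau$ is a small multiple of $x^\sigma$.
\end{proof}

\begin{proof}[Proof of the second limit]
Say that $x$ is \emph{occupied from time $t_0$} if $u\geq1/2$ on $[t_0,\infty)\times[x-1,x+1]$.

\smallskip
Claim: Let $x_0$ be occupied from time $t_0$, and let $\ell$ be large. If $x_0+\ell$ is the left endpoint of a $\rho$-trap $I$ with $\rho\asymp\ell^{-1/m}$, then $x_0+\ell$ is occupied from time $t_0+\ell/c^*+C\ell^\sigma$.

Proof of Claim: Changing the phase, we take $t_0=x_0=0$. Let $w\leq u$ be the solution with datum $\frac12\one_{[-1,1]}$. Choose $\gamma>\lambda_1$ and $c_2,c_3$ with $c_1:=\gamma/\mu(\gamma)<c_2<c_3<1/\mu_1$. Then
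\begin{equation}\label{wsmall}
w(t,x)\leq Ce^{-\mu(\gamma)(x-c_1t)} .
\end{equation}

Let $X_s$ be the Brownian motion with generator $\partial_{xx}$, and $\tau_z$ its hitting time of $z$. By the Feynman--Kac formula,
\[
\mathbb E_{z+l}\exp\int_0^{\tau_z}\big(r(X_s)-\lambda_1-\ep\big)ds=\frac{\phi_{\lambda_1+\ep}(z+l)}{\phi_{\lambda_1+\ep}(z)}=:R(\ep).
\]
Take $\ep=l^{-2/m}$. Since $1/c_3>\mu_1$, Lemma \ref{fluct} gives, for large $l$,
\begin{equation}\label{fast}
\mathbb E_{z+l}\Big[e^{\int_0^{\tau_z}(r-\lambda_1)};\ \tau_z\leq\frac{l}{c_3}\Big]\geq R(2\ep)-e^{-\ep l/c_3}R(\ep)\geq e^{-\mu_0l-Cl^\sigma}.
\end{equation}

Let $z_0=0$ and $z_j=(c_3/c_2)^{j-N}\ell$ for $1\leq j\leq N$, where $N$ is chosen so that $z_1$ lies between two large fixed constants. Start $X$ at $\ell$, and let $\mathcal G$ be the event that $\tau_{z_{j-1}}-\tau_{z_j}\leq(z_j-z_{j-1})/c_3$ for all $j$. On $\mathcal G$, for $\tau_{z_j}\leq s\leq\tau_{z_{j-1}}$ we have $X_s\geq z_{j-1}$ and $\tau_0-s\leq z_j/c_3$. So $X_s\geq c_2(\tau_0-s)-C$ for $s\leq\tau_0$, and \eqref{wsmall} gives
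\[
\int_0^{\tau_0}w(\lceil\tau_0\rceil-s,X_s)\,ds\leq C .
\]
Now apply the Feynman--Kac formula to $w$, with the potential $r(1-w)$, and stop at $\tau_0$. We have $w\geq c$ on $[0,1]\times\{0\}$. By the strong Markov property and \eqref{fast},
\[
\sum_{1\leq n\leq\ell/c_3+1}e^{-\lambda_1n}w(n,\ell)\geq c\,\mathbb E_\ell\Big[e^{\int_0^{\tau_0}(r-\lambda_1)};\ \mathcal G\Big]\geq e^{-\mu_0\ell-C\ell^\sigma}.
\]

Choose $n$ giving the largest term. Note that $|I|=1/\rho\leq C\ell^\sigma$, since $m\geq3$. The parabolic Harnack inequality and comparison with the heat equation yield
\[
w(n+1+|I|,\cdot)\geq\zeta_0:=e^{\lambda_1n-\mu_0\ell-C\ell^\sigma}\quad\text{on }I .
\]
Let $\psi_I$ be the principal Dirichlet eigenfunction of $\cL$ on $I$, with maximum $1$. Its eigenvalue satisfies $\lambda_1-C\ell^{-2/m}\leq\lambda_I\leq\lambda_1$. If $\zeta'=\lambda_I\zeta-(r_0+1)\zeta^2$ and $\zeta(0)=\zeta_0$, then $\zeta(t)\psi_I$ is a subsolution. The function $\zeta$ stays above a fixed positive constant after the time
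\[
|\ln\zeta_0|/\lambda_I\leq\ell/c^*-n+C\ell^\sigma .
\]
The Harnack inequality and $O(|I|)$ applications of Lemma \ref{hair} now prove the claim.

\smallskip
By Lemma \ref{trap} and the density property stated after \eqref{arith}, every interval of large length $l$ contains the left endpoint of a $\rho$-trap with $\rho=Cl^{-1/m}$. Given a large $x$, choose such a point in each of the intervals $[4^j,2\cdot4^j]$ and $[x-2\cdot4^j,x-4^j]$, for $j\geq j_0$ and $4^j\leq x/8$. Here $j_0$ is large and fixed. List these points in increasing order. Each point of index $j$, except the first point, is at a distance comparable to $4^j$ from its predecessor. So the claim applies to every consecutive pair.

By Lemma \ref{hair}, the first point is occupied from a bounded time, and $x$ is occupied a bounded time after the last point. The errors form two geometric series. Hence every $x\geq0$ is occupied from time $x/c^*+C(1+x)^\sigma$. One more application of Lemma \ref{hair} gives the second limit.
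\end{proof}

\end{document}
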